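\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathcal{Q}}
\def\RR{\mathcal{R}}
\def\J{\mathcal{J}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\p{\mathcal{P}}
\def\ep{\epsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Sharp dependence on the degree]{The Polynomial Carleson Operator: sharp dependence on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L^p$ norm, $1<p<\infty$, of the Polynomial Carleson operator of degree $d$ is $O(\log d)$ in every dimension, and that this is optimal. For $p\geq 2$ and any nonzero homogeneous kernel, the norm is comparable to $p+\log d$.

The same method proves that on the real line the Carleson operator with rational phases of bounded degree is bounded on $L^p$.
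\end{abstract}

\maketitle

\section{\bf Introduction}

The subject of this paper is the quantitative form of Stein's conjecture on the Polynomial Carleson operator:

\medskip
\noindent{\bf Problem.} {\it Let $\Q_{d,m}$ be the space of real polynomials on $\R^m$ of degree at most $d$, $d\geq1$, let $K$ be a Calder\'on--Zygmund kernel, and set
\begin{equation}\label{op}
C_{d,m}f(x):=\sup_{Q\in\Q_{d,m}}\ \sup_{0<a<b}\Big|\int_{a<|x-y|<b}e^{iQ(y)}K(x,y)f(y)\,dy\Big|.
\end{equation}
For $1<p<\infty$, find the order of growth of $\|C_{d,m}\|_{p\to p}$ as $d\to\infty$.}
\medskip

The finiteness of this norm contains the theorem of Carleson and Hunt (\cite{c}, \cite{h}; see also \cite{f}). It was proved by Lie \cite{l1} for $m=1$, and by Zorin-Kranich \cite{zk} and Lie \cite{l2} for general $m$. A recent account of the area is given in \cite{hl}. These proofs count the tiles in a ball of $\Q_{d,m}$, a quantity exponential in $\dim\Q_{d,m}$. The general theorem of \cite{b} has an explicit constant $2^{O(a^3)}$, where the doubling parameter $a$ is, for polynomials, at least of order $d$. To our knowledge no bound of polynomial growth in $d$ has been proved.

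Much more is known for a single phase and a convolution kernel. Stein and Wainger \cite{sw1} bounded $|\mathrm{p.v.}\int e^{iQ(t)}\,dt/t|$ uniformly over $\Q_{d,1}$. Carbery, Wainger and Wright conjectured that the best bound is of order $\log d$, and Parissis \cite{p} proved this. Higher dimensions were treated in \cite{pp}. The Problem is the maximal counterpart of that conjecture.

Throughout, we fix $0<\tau\leq1$ and assume that:
\begin{itemize}
\item $|K(x,y)|\leq|x-y|^{-m}$;
\item $|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\leq|x-x'|^\tau|x-y|^{-m-\tau}$ whenever $2|x-x'|\leq|x-y|$;
\item the operators with kernels $K(x,y)\chi_{\{a<|x-y|<b\}}$ have norm at most $1$ on $L^2(\R^m)$.
\end{itemize}

\medskip
\noindent{\bf Main Theorem.} {\it For all $d\geq1$ and $1<p<\infty$, with $p'=p/(p-1)$,
\begin{equation}\label{main}
\|C_{d,m}f\|_p\lesssim_{m,\tau}\big(p+(p')^2\log(d+1)\big)\|f\|_p.
\end{equation}
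If $K$ is a nonzero convolution kernel, homogeneous of degree $-m$, then
\begin{equation}\label{lower}
\|C_{d,m}\|_{p\to p}\gtrsim_K p+\log(d+1).
\end{equation}}

\begin{obs}
Ricci and Stein \cite{rs} proved that the singular integral with kernel $e^{iQ(x,y)}K(x,y)$, where $Q$ is a real polynomial of degree $d$, is bounded on $L^p$ uniformly in the coefficients of $Q$. Its truncations are dominated by $C_{d,m}$, so its norm is $O(\log d)$. The example in Section \ref{slower} shows that this too is optimal.
\end{obs}

The method also reaches a larger class of phases. Let $\RR_d$ be the set of quotients of real polynomials in one variable of degree at most $d$. Define $C^{\rm rat}_d$ by \eqref{op}, with $m=1$ and $\RR_d$ in place of $\Q_{d,1}$.

\begin{thm}\label{rat}
For $1<p<\infty$ we have $\|C_d^{\rm rat}\|_{p\to p}\lesssim_{p,\tau}d^2\log(d+1)$.
\end{thm}

For a single rational phase in the convolution case, bounds uniform in the coefficients are due to Folch-Gabayet and Wright (\cite{fw1}, \cite{fw2}). For $C_d^{\rm rat}$ the boundedness itself appears to be new. We do not obtain its sharp order in $d$; see 3) in the Remarks section.

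Three ideas are taken from Lie's work \cite{l1}, \cite{l2}:
\begin{enumerate}
\item tiles are compared through a \emph{geometric factor} of the difference of their phases;
\item a weak van der Corput estimate is all that one needs to know about the interaction of two tiles;
\item the sets where many tiles overlap are treated by a stopping-time iteration on the level sets of a counting function.
\end{enumerate}
We sort the tiles by the size of the local coefficients of $f$, in the manner of \cite{c} and \cite{h}, and not by mass. The new element is a hierarchy of about $\log_2d$ nested tile selections. Each of them halves the degree of the part of the phase that is still unknown, at a cost independent of $d$. Halving the degree is the device used by Parissis \cite{p} for a single integral. No form of Carleson's theorem is assumed.

\section{\bf Notations and construction of the tiles}

Constants $C$, $C_i$, and those implied by $\lesssim$, depend only on $m$ and $\tau$ unless indicated otherwise. A dyadic cube $I\subset\R^m$ has center $c(I)$ and side length $l(I)=2^{s(I)}$. The dyadic cube of side $2^s$ containing $x$ is $I_s(x)$. For $k\geq1$ we put
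$$\J_k(I):=\{J\text{ dyadic}\,:\,J\subset3I,\ l(J)=2^{-k}l(I)\}.$$
The average of $g$ over $J$ is $\av{g}{J}$, $M$ is the uncentered maximal operator over cubes, and $M_rf:=(M|f|^r)^{1/r}$.

To treat both theorems together, we let $\Q$ stand for either $\Q_{d,m}$ or, when $m=1$, $\RR_d$. A function is \emph{regular on $I$} if it is holomorphic near the closed polydisc with center $c(I)$ and radius $24\,l(I)$. It is then regular on every smaller dyadic cube contained in $3I$.\footnote{A reader interested only in polynomials can ignore every mention of regularity.}

\begin{defn}[\textsf{Tiles and geometric factors}]
A {\bf tile} is a pair $P=(I_P,Q_P)$, where $I_P$ is a dyadic cube and $Q_P\in\Q$ is regular on $I_P$. For $R$ regular on $I$ and an integer $\nu\geq0$, the {\bf geometric factor modulo degree $\nu$} is the seminorm
$$\Delta^\nu_R(I):=\sum_{|\alpha|>\nu}\frac{|\partial^\alpha R(c(I))|}{\alpha!}\,(6\,l(I))^{|\alpha|}.$$
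We also set $\Delta^\infty_R(I):=0$.
\end{defn}

On $3I$, the function $R$ differs from its Taylor polynomial of degree $\nu$ at $c(I)$ by at most $\Delta_R^\nu(I)$.

\begin{lem}[\textsf{Change of scale}]\label{scale}
If $R$ is regular on $I$, $3I'\subseteq3I$ and $h=s(I)-s(I')$, then
$$\Delta^\nu_R(I')\leq2^{-h(\nu+1)/2}\Delta^\nu_R(I).$$
\end{lem}

\begin{proof}
We may assume $h\geq1$. Let $l=l(I)$, and let $a_\alpha$, $b_\beta$ be the Taylor coefficients of $R$ at $c(I)$, $c(I')$. Each coordinate of $c(I)-c(I')$ is at most $\frac32l$ in modulus, and $b_\beta$ involves only the $a_\alpha$ with $\alpha\geq\beta$. By the binomial theorem,
$$\sum_{|\beta|>\nu}|b_\beta|(\tfrac92l)^{|\beta|}\leq\sum_{|\alpha|>\nu}|a_\alpha|(6l)^{|\alpha|}.$$
It remains to note that $6\,l(I')/(\frac92l)=\frac43\,2^{-h}\leq2^{-h/2}$.
\end{proof}

The degrees that we will use are
$$\nu_0:=\infty,\qquad\nu_1:=d,\qquad\nu_{j+1}:=\lfloor\nu_j/2\rfloor\quad(j\geq1).$$
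The first to vanish is $\nu_D$, where $D:=\lfloor\log_2d\rfloor+2$.

\section{\bf Discretization}

Choose a smooth $\psi$ supported in $[\frac14,1]$ with $\sum_{s\in\Z}\psi(2^{-s}t)=1$ for $t>0$, and let
$$K_s(x,y):=K(x,y)\psi(2^{-s}|x-y|),\qquad T_sg(x):=\int K_s(x,y)g(y)\,dy.$$
Then $|K_s|\lesssim2^{-sm}$, and $K_s$ is $\tau$-H\"older in each variable with constant $\lesssim2^{-s(m+\tau)}$. Let $s=s(I)$ and $x,x'\in I$. Since $K_s(x,\cdot)$ vanishes outside $3I$, we have
\begin{align}
|T_sg(x)|&\lesssim\max_{J\in\J_k(I)}|\av{g}{J}|+2^{-k\tau}\av{|g|}{3I},\label{one}\\
|T_sg(x)-T_sg(x')|&\lesssim(2^{-s}|x-x'|)^\tau\av{|g|}{3I}.\label{hold}
\end{align}
For \eqref{one}, freeze $K_s(x,\cdot)$ on each $J$. We also use the classical consequence of Cotlar's inequality (\cite{s}, Chapter I, \S7):
\begin{equation}\label{cot}
\Big\|\sup_{a\leq b}\Big|\sum_{s=a}^bT_sg\Big|\Big\|_2\lesssim\|g\|_2.
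\end{equation}

Fix a large integer $s_*$ and define
\begin{equation}\label{T}
Tf(x):=\sup\Big|\sum_{s=a}^bT_s(e^{iQ}f)(x)\Big|,
\end{equation}
where the supremum is over $-s_*\leq a\leq b\leq s_*$ and over all $Q\in\Q$ regular on $I_b(x)$. A sharply truncated integral differs from a sum over consecutive scales by $O(Mf(x))$. Thus \eqref{main} follows from the same bound for $T$, uniform in $s_*$.

\section{\bf Quantifying the interactions between tiles}

\subsection{A van der Corput estimate with control on the degree}

We recall two facts about a real polynomial $A$ of degree at most $n$ on $U=[-\frac12,\frac12]^m$. The first is the Remez inequality of Brudnyi and Ganzburg \cite{bg}: for $E\subset U$ of positive measure,
\begin{equation}\label{remez}
\sup_U|A|\leq(4m/|E|)^n\sup_E|A|.
\end{equation}
The second is Bernstein's growth estimate, applied in each variable: for $z\in\C^m$ with $|z|_\infty\leq\rho$ and $\rho\geq1$,
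\begin{equation}\label{bern}
|A(z)|\leq(5\rho)^{mn}\sup_U|A|.
\end{equation}

\begin{lem}[\textsf{Inverse van der Corput estimate}]\label{vdc}
Let $\nu\geq1$, and let $S\in\Q_{\nu,m}$, or $m=1$ and $S\in\RR_\nu$. Suppose that $|\av{e^{iS}}{J}|>\delta$ for a cube $J$, where $0<\delta\leq\frac12$. Let $\rho\geq1$. If $|z-c(J)|_\infty\leq\rho\,l(J)$ and $z$ is at distance at least $l(J)/\rho$ from every pole of $S$, then
$$l(J)\,|\nabla S(z)|\leq(\rho/\delta)^{C\nu}.$$
\end{lem}

\begin{proof}
We may take $J=U$. Write $\partial_iS=A/B$ with $A,B$ real of degree at most $2\nu$. Here $B=1$ in the polynomial case, and otherwise the zeros of $B$ are the poles of $S$. Let $E=\{y\in U:|\partial_iS(y)|\leq\Lambda\}$.

On each line in the $i$-th direction, $U\setminus E$ splits into $O(\nu)$ intervals on which $\partial_iS$ is smooth and monotone. By the first derivative test, $|\int_{U\setminus E}e^{iS}|\lesssim\nu/\Lambda$. With $\Lambda=C\nu/\delta$, the hypothesis therefore forces $|E|\geq\delta/2$. From \eqref{remez} and \eqref{bern},
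$$|A(z)|\leq(5\rho)^{2m\nu}(8m/\delta)^{2\nu}\Lambda\sup_U|B|.$$
If $\zeta$ is a zero of $B$ and $y\in U$, then $|y-\zeta|\leq3\rho^2|z-\zeta|$. Hence $\sup_U|B|\leq(3\rho^2)^{2\nu}|B(z)|$, and the lemma follows.
\end{proof}

\subsection{Halving the degree}

The point of the next lemma is that the number of scales one has to wait does not depend on $d$ or $j$.

\begin{lem}[\textsf{Interaction lowers the degree}]\label{half}
There is $C_1\geq1$ with the following property. Let $0\leq j<D$, $k\geq1$ and $0<\delta\leq\frac14$. Let $(I,Q)$, $(I,Q')$ be tiles and $R=Q-Q'$. Assume that
$$\Delta_R^{\nu_j}(I)\leq2\delta\qquad\text{and}\qquad|\av{e^{iR}}{J}|>3\delta\ \text{ for some }J\in\J_k(I).$$
Then $\Delta^{\nu_{j+1}}_R(I')\leq\delta$ for every dyadic $I'\subset I$ with
$$s(I)-s(I')\geq C_1\big(k+\log_2(1/\delta)\big).$$
\end{lem}

\begin{proof}
If $j=0$, let $\nu=2d$ and $S=R$. If $j\geq1$, let $\nu=\nu_j$ and let $S$ be the Taylor polynomial of $R$ of degree $\nu$ at $c(I)$. In both cases $|\av{e^{iS}}{J}|>\delta$ and $\nu_{j+1}+1\geq\nu/2$.

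Lemma \ref{vdc}, with $\rho=14\cdot2^k$, gives $l(I)|\nabla S|\leq(2^k/\delta)^{C\nu}$ on the polydisc with center $c(I)$ and radius $12\,l(I)$. By Cauchy's estimates, with a larger $C$,
$$\Delta_R^{\nu_{j+1}}(I)\leq\Delta^0_R(I)\leq\Delta_S^0(I)+2\delta\leq(2^k/\delta)^{C\nu}.$$
With $h=s(I)-s(I')$, Lemma \ref{scale} yields
$$\Delta_R^{\nu_{j+1}}(I')\leq\big(2^{-h/4}(2^k/\delta)^C\big)^\nu.$$
This is at most $\delta$ when $C_1$ is large.
\end{proof}

\section{\bf The proof of the main theorem}

\subsection{Main Proposition}

For a dyadic cube $I_0$, define $T_{I_0}$ by \eqref{T} with the extra restriction $b\leq s(I_0)$.

\medskip
\noindent{\bf Main Proposition.} {\it Let $1<r\leq2$, $\lambda\geq1$ and
$$G:=\{x\in I_0:M_rf(x)\leq6^{-m}\}.$$
Then}
$$\big|\{x\in G:T_{I_0}f(x)>C(r'D+\lambda)\}\big|\lesssim e^{-\lambda}|I_0|.$$

We deduce the bound for $T$ by a good-$\lambda$ argument, as in \cite{hy}. Let $f\in L^p$. Since $Tf\lesssim s_*Mf$, we know that $Tf\in L^p$. Moreover, $Tf$ is lower semicontinuous inside each dyadic cube of side $2^{-s_*}$. So for $\alpha>0$ the set $\{Tf>\alpha\}$ is, up to a null set, the union of the maximal dyadic cubes $I_0$ that it contains.

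The parent of such an $I_0$ contains a point $x'$ with $Tf(x')\leq\alpha$. Applying \eqref{hold} to the scales $s>s(I_0)$, we get
$$Tf(x)\leq\alpha+CMf(x)+T_{I_0}f(x),\qquad x\in I_0.$$
Let $\gamma^{-1}$ be a large multiple of $r'D+\lambda$. The Main Proposition, applied to a multiple of $f$, gives
$$|\{Tf>2\alpha,\ M_rf\leq\gamma\alpha\}|\leq Ce^{-\lambda}|\{Tf>\alpha\}|.$$
Choose $\lambda=p+O(1)$ so that $C2^pe^{-\lambda}\leq\frac12$. Integration in $\alpha$ shows that $\|Tf\|_p\leq4\gamma^{-1}\|M_rf\|_p$. For $r=\min(2,\frac{p+1}2)$ we have $r'\leq2p'$ and $\|M_r\|_{p\to p}\lesssim p'$. Since $pp'=p+p'$, we conclude that
\begin{equation}\label{Tb}
\|Tf\|_p\lesssim\big(p+(p')^2D\big)\|f\|_p
\end{equation}
for both choices of $\Q$. This proves \eqref{main}.

\subsection{The lower bound}\label{slower}

Constants in this subsection may depend on $K$. Write the convolution kernel as $K(y)=\Omega(y)|y|^{-m}$, with $\Omega$ homogeneous of degree zero. The $L^2$ hypothesis forces $\Omega$ to have mean zero on the sphere. There is a real $\theta$, smooth away from $0$ and homogeneous of degree zero, such that
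$$\kappa:=\int_{S^{m-1}}\Omega\,e^{i\theta}\neq0.$$
Indeed, one can take a small multiple of any such function that is not orthogonal to $\Omega$.

Let $f(y)=e^{i\theta(-y)}\chi_{\{|y|<1\}}$. For small $|x|$ we have
$$\mathrm{p.v.}\,K*f(x)=\kappa\log(1/|x|)+O(1).$$
To see this, use cancellation on $|y|\leq2|x|$ and replace $K(x-y)$ by $K(-y)$ elsewhere. Integrating over $|x|<e^{-Cp}$ gives $\|C_{d,m}\|_{p\to p}\gtrsim p$.

Next let $d$ be large and $\rho=d^{-1/2}$. The function $\theta_\rho(y)=\theta(y)\min(1,|y|/\rho)$ has Lipschitz constant $O(1/\rho)$. By Jackson's theorem, some $Q\in\Q_{d,m}$ satisfies $|Q-\theta_\rho|\lesssim\rho$ on $[-1,1]^m$. By Markov's inequality, $|\nabla Q|\lesssim d^2$ there. Use cancellation on $|y|<d^{-2}$, replace $Q$ by $\theta_\rho$ elsewhere, and use cancellation again on $d^{-2}<|y|<\rho$. This gives
$$\mathrm{p.v.}\int_{|y|<1}e^{iQ(y)}K(y)\,dy=\tfrac\kappa2\log d+O(1).$$
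Hence the convolution of $\mathrm{p.v.}\,e^{iQ}K$ with $\chi_{\{|y|<2\}}$ has modulus $\gtrsim\log d$ on the unit ball. This completes the proof of \eqref{lower}.

\subsection{Reduction of the Main Proposition}

Fix $f$, $r$, $I_0$ and $G$. A dyadic cube $I\subseteq I_0$ is \emph{admissible} if it meets $G$ and $s(I)\geq-s_*$. There are finitely many such cubes. For each of them, and each $J\in\J_k(I)$,
\begin{equation}\label{adm}
\av{|f|}{3I}\leq1,\qquad\av{|f|^r}{J}\leq2^{(k-1)m},\qquad\av{|f|}{J}\leq2^{(k-1)m}.
\end{equation}
For $n\geq0$ let
$$k_n:=\lceil n/\tau\rceil+1,\qquad\delta_n:=2^{-C_0r'n}.$$
We take $C_0$ large enough for Lemma \ref{pack} below, and so large that
\begin{equation}\label{par}
2\delta_n\leq\delta_{n-1},\qquad4\delta_n2^{mk_n}\leq2^{-n}\qquad(n\geq1).
\end{equation}
Set $N_0:=0$ and, for $n\geq1$,
$$L_n:=\big\lceil C_1\big(k_n+\log_2(1/\delta_n)\big)\big\rceil,\qquad N_n:=DL_n.$$
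Then $n\leq N_n\lesssim r'nD$.

\begin{defn}[\textsf{Heavy tiles}]
A tile $(I,Q)$ is {\bf $n$-heavy} if $I$ is admissible and $|\av{e^{iQ}f}{J}|>2^{-n}$ for some $J\in\J_{k_n}(I)$.
\end{defn}

By \eqref{adm}, no tile is $0$-heavy. We will derive the Main Proposition from two statements. The first says that a phase which is heavy at many scales must be close to one from a short list.

\medskip
\noindent{\bf Proposition 1} [\textsf{Control over the heavy tiles}]

{\it For each $n\geq1$ there is a finite family $\F_n$ of tiles with admissible cubes such that
\begin{equation}\label{count}
\sum_{P\in\F_n}|I_P|\leq e^{N_n}|I_0|
\end{equation}
and the following holds. Let $x\in G$, $Q\in\Q$ and $s\geq-s_*$. If $(I_{s'}(x),Q)$ is an $n$-heavy tile for more than $N_n$ scales $s'\geq s$, then some $P\in\F_n$ satisfies}
$$3I_s(x)\subseteq3I_P\qquad\text{\it and}\qquad\Delta^0_{Q-Q_P}(I_s(x))\leq\delta_n.$$

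\medskip
\noindent{\bf Proposition 2} [\textsf{Control over a tree with gaps}]

{\it Let $|g|=|f|$, $k\geq1$ and $2^{-k\tau}\leq\ep\leq2$. Call an admissible cube $I$ {\bf good} if $|\av{g}{J}|\leq\ep$ for all $J\in\J_k(I)$, and {\bf bad} otherwise. Let $I_*$ be admissible and let $N\geq0$ be an integer. For $x\in G\cap I_*$ put
$$V(x):=\max_a\Big|\sum_{\substack{a\leq s\leq s(I_*)\\ I_s(x)\text{ good}}}T_sg(x)\Big|,$$
where $a\geq-s_*$ is such that at most $N$ of the cubes $I_s(x)$, $a\leq s\leq s(I_*)$, are bad. Then, for $\lambda\geq1$,}
$$\big|\{x\in G\cap I_*:V(x)>C\sqrt\ep\,(N+\lambda)\}\big|\leq e^{-\lambda}|I_*|.$$

\begin{proof}[Proof of the Main Proposition]
\emph{The exceptional set.} Let $n\geq1$ and $P\in\F_n$, and let $I_*\subset3I_P$ be admissible with $l(I_*)=l(I_P)$. Apply Proposition 2 with
\begin{equation}\label{data}
g=e^{iQ_P}f,\qquad k=k_{n-1},\qquad\ep=2^{2-n},\qquad N=N_{n-1}+1,
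\end{equation}
and with $\lambda+N_n+n$ in place of $\lambda$. By \eqref{count}, the union $E$ of all the resulting sets has measure $\lesssim e^{-\lambda}|I_0|$. Outside $E$, each of these functions $V$ satisfies
\begin{equation}\label{V}
V\lesssim2^{-n/2}(N_n+\lambda).
\end{equation}

Fix $x\in G\setminus E$, and fix $Q,a,b$ as in the definition of $T_{I_0}f(x)$. Write $I_s=I_s(x)$ and $t_s=T_s(e^{iQ}f)(x)$. To each $s\in[a,b]$ we attach two numbers in $\{1,2,\dots,\infty\}$:
\begin{itemize}
\item $u(s)$, the least $n$ for which $(I_s,Q)$ is $n$-heavy;
\item $v(s)$, the least $n$ for which some $P\in\F_n$ satisfies
\begin{equation}\label{cap}
3I_s\subseteq3I_P\qquad\text{and}\qquad\Delta^0_{Q-Q_P}(I_s)\leq2\delta_n.
\end{equation}
\end{itemize}
By \eqref{one} we have $|t_s|\lesssim2^{-u(s)}$. By Lemma \ref{scale}, $v$ is nondecreasing, so each set $B_n:=\{s:v(s)=n\}$ is an interval.

\emph{Transitional scales.} Call $s$ \emph{transitional} if $u(s)<v(s)$. At most $N_n$ transitional scales have $u(s)=n$, since otherwise Proposition 1 would give $v(s)\leq n$ at the smallest of them. Therefore
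\begin{equation}\label{trans}
\sum_{s\text{ transitional}}|t_s|\lesssim\sum_{n\geq1}2^{-n}N_n\lesssim r'D.
\end{equation}
This accounts for $B_\infty$, where every scale is transitional or has $t_s=0$.

\emph{The remaining scales.} Let $n<\infty$ and $B_n=[a_n,b_n]\neq\emptyset$. Choose $P\in\F_n$ satisfying \eqref{cap} at $s=b_n$. We use the data \eqref{data}, with $I_*=I_{s(I_P)}$. Put $\omega=(Q-Q_P)(x)$. For $s\in B_n$, Lemma \ref{scale} gives
\begin{equation}\label{close}
|Q-Q_P-\omega|\leq4\delta_n2^{-(b_n-s)/2}\quad\text{on }3I_s.
\end{equation}
If $s\in B_n$ and $I_s$ is bad, then \eqref{close}, \eqref{adm} and \eqref{par} show that $(I_s,Q)$ is $(n-1)$-heavy. Such a scale is transitional, and so is covered by \eqref{trans}.

We claim that at most $N_{n-1}+1$ of the cubes $I_s$, $a_n\leq s\leq s(I_P)$, are bad. For $n=1$ there are no bad cubes. Let $n\geq2$. If $s<s(I_P)$ and $I_s$ is bad, then $(I_s,Q_P)$ is an $(n-1)$-heavy tile. Were the claim false, Proposition 1 applied to the phase $Q_P$ would give $P'\in\F_{n-1}$ with $3I_{a_n}\subseteq3I_{P'}$ and
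$$\Delta^0_{Q-Q_{P'}}(I_{a_n})\leq2\delta_n+\delta_{n-1}\leq2\delta_{n-1}.$$
This contradicts $v(a_n)=n$.

By the claim, the sum of $T_sg(x)$ over the good scales of $B_n$ has modulus at most $2V(x)$. Using \eqref{close} and \eqref{V}, we get
$$\Big|\sum_{s\in B_n,\ I_s\text{ good}}t_s\Big|\lesssim\delta_n+2^{-n/2}(N_n+\lambda).$$
Summing in $n$ and adding \eqref{trans}, we obtain $|\sum_{s=a}^bt_s|\lesssim r'D+\lambda$.
\end{proof}

\section{\bf The proofs of Propositions 1 and 2}

\subsection{Proof of Proposition 1}

Fix $n\geq1$. We write $k,\delta,L$ for $k_n,\delta_n,L_n$, and ``heavy'' for ``$n$-heavy''. For each heavy tile $P$, fix $J_P\in\J_k(I_P)$ with $|\av{e^{iQ_P}f}{J_P}|>2^{-n}$.

\begin{defn}[\textsf{Separated family}]
A family of heavy tiles is {\bf separated} if any two distinct members $P,P'$ with $3I_{P'}\subseteq3I_P$ and $J_{P'}\subseteq J_P$ satisfy
$$|\av{e^{i(Q_{P'}-Q_P)}}{J_{P'}}|\leq3\delta.$$
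\end{defn}

Separation gives no decay that could be summed over all tiles. As in \cite{l1} and \cite{l2}, we therefore cut the family into layers of bounded overlap.

\begin{lem}[\textsf{Packing}]\label{pack}
Let $C_0$ be large. If $\p$ is a finite separated family and $3I_P\subseteq3I$ for all $P\in\p$, then $\sum_{P\in\p}|I_P|\leq\delta^{-1}|I|$.
\end{lem}

\begin{proof}
Set
$$H=2^{(km+n+1)/(r-1)},\qquad B=8\cdot3^m2^{km+2n}H^2,\qquad N=\lceil2B\rceil.$$
Since $B\leq2^{Cr'n}$, a large $C_0$ ensures $6\delta N\leq1$ and $2\cdot3^mB\leq\delta^{-1}$. Let $f_0=f\chi_{\{|f|\leq H\}}$. By \eqref{adm}, $\av{|f-f_0|}{J_P}\leq H^{1-r}2^{km}=2^{-n-1}$. Hence
\begin{equation}\label{f0}
|\av{e^{iQ_P}f_0}{J_P}|\geq2^{-n-1},\qquad P\in\p.
\end{equation}

The triples of dyadic cubes can be divided into $3^m$ classes, in each of which two cubes are nested or disjoint (the three lattice theorem, \cite{ln}). So we may assume that all the $3I_P$ lie in one class, and it suffices to prove $\sum|I_P|\leq2B|I|$.

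List $\p$ in order of nonincreasing $l(I_P)$. The \emph{depth} of $P$ is the number of tiles $P'$, listed no later than $P$, with $3I_{P'}\supseteq3I_P$. The tiles whose tripled cubes contain a given point have depths $1,2,3,\dots$, each occurring once. For $i\geq0$ let $\p_i$ consist of the tiles with depth in $(iN,(i+1)N]$, and let $\Omega_i=\bigcup_{P\in\p_i}3I_P$. The counting function $\sum_{P\in\p_i}\chi_{3I_P}$ is at most $N$, and it equals $N$ on $\Omega_{i+1}$.

Put $\sigma=\sum_{P\in\p_i}|J_P|$ and $\Phi=\sum_{P\in\p_i}c_Pe^{iQ_P}\chi_{J_P}$, where $|c_P|=1$. For each $P'\in\p_i$ there are at most $N$ tiles $P\in\p_i$ with $J_P\supseteq J_{P'}$, and they all satisfy $3I_P\supseteq3I_{P'}$. By separation,
$$\|\Phi\|_2^2\leq(1+6\delta N)\sigma\leq2\sigma.$$
For a suitable choice of the $c_P$, \eqref{f0} gives
$$2^{-n-1}\sigma\leq\int f_0\Phi\leq H|\Omega_i|^{1/2}(2\sigma)^{1/2}.$$
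Consequently
$$N|\Omega_{i+1}|\leq\sum_{P\in\p_i}|3I_P|=3^m2^{km}\sigma\leq B|\Omega_i|.$$
Thus $|\Omega_i|\leq2^{-i}|3I|$, and summation in $i$ finishes the proof.
\end{proof}

\begin{defn}[\textsf{Trees}]
For $0\leq j\leq D$, the {\bf tree of order $j$} with top $P$ is the set $\T_j(P)$ of tiles $(I,Q)$ such that $I$ is admissible, $3I\subseteq3I_P$ and $\Delta^{\nu_j}_{Q-Q_P}(I)\leq\delta$.
\end{defn}

By Lemma \ref{scale}, a tile stays in a tree when its cube is replaced by an admissible subcube.

\medskip
\noindent\textsf{Selection algorithm.}
\begin{itemize}
\item The only top of order $0$ is $(I_0,0)$. Its tree contains every tile with an admissible cube.
\item Let $P$ be a top of order $j<D$. Run through the scales from the largest to the smallest. At each scale, keep adding heavy tiles of $\T_j(P)$ of that scale to a family $\p_j(P)$, as long as this can be done with the family remaining separated. By Lemma \ref{pack} the process stops.
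\item The members of the families $\p_j(P)$ are the tops of order $j+1$.
\item $\F_n$ is the set of tops of order $D$.
\end{itemize}

Applying Lemma \ref{pack} at each order gives $\sum_{P\in\F_n}|I_P|\leq\delta^{-D}|I_0|$, which implies \eqref{count}.

Now let $P'=(I,Q)$ be a heavy tile in $\T_j(P)$, where $P$ is a top of order $j<D$. There is $P''\in\p_j(P)$ with
$$3I\subseteq3I_{P''}\qquad\text{and}\qquad|\av{e^{i(Q-Q_{P''})}}{J_{P'}}|>3\delta.$$
Indeed, if $P'$ was selected we take $P''=P'$, and otherwise we take a tile that prevented its selection. Both tiles belong to $\T_j(P)$, so Lemma \ref{scale} gives $\Delta^{\nu_j}_{Q-Q_{P''}}(I)\leq2\delta$. From Lemma \ref{half} we conclude that
\begin{equation}\label{step}
(I',Q)\in\T_{j+1}(P'')\quad\text{for all admissible }I'\subset I\text{ with }s(I')\leq s(I)-L.
\end{equation}

Finally, let $x,Q,s$ be as in the proposition, and call $s'$ heavy if $(I_{s'}(x),Q)$ is a heavy tile. Let $s_0$ be the largest heavy scale, and let $s_{j+1}$ be the largest heavy scale not exceeding $s_j-L$. At most $(j+1)L$ heavy scales exceed $s_j-L$. Since more than $DL$ heavy scales are at least $s$, the scales $s_0,\dots,s_D$ exist and $s_D\geq s$.

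By \eqref{step} and induction, $(I_{s_j}(x),Q)\in\T_j(P_j)$ for some top $P_j$ of order $j$. Hence $(I_s(x),Q)\in\T_D(P_D)$. As $\nu_D=0$, this is the required conclusion. \qed

\subsection{Proof of Proposition 2}

For admissible $I'\subseteq I$ and $x\in I'$, let $\Sigma_{I',I}(x)$ be the sum of $T_sg(x)$ over those $s\in[s(I'),s(I)]$ for which $I_s(x)$ is good. By \eqref{one} and \eqref{adm}, each term is $O(\ep)$. Together with \eqref{hold}, this gives
\begin{equation}\label{osc}
|\Sigma_{I',I}(x)-\Sigma_{I',I}(x')|\lesssim\sum_{h\geq0}\min(\ep,2^{-h\tau})\lesssim\sqrt\ep,\qquad x,x'\in I'.
\end{equation}

\emph{Step 1: no gaps.} Let $I$ be good. Let $\G$ be the set of admissible $I'\subseteq I$ such that every dyadic cube $I''$ with $I'\subseteq I''\subseteq I$ is good. For $x\in I$ put $W_I(x)=\max_{x\in I'\in\G}|\Sigma_{I',I}(x)|$. We claim that
\begin{equation}\label{W}
\int_IW_I\lesssim\ep|I|.
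\end{equation}

Consider $\J=\bigcup_{I'\in\G}\J_k(I')$. If $J\in\J\setminus\J_k(I)$, then the parent of $J$ is in $\J$. Since $k\geq1$, so are all the children of that parent. Hence the minimal cubes of $\J$ partition $3I$. On $3I$ write $g=g_1+g_2$, where $g_1=\av{g}{J}$ on each minimal cube $J$. Then $|g_1|\leq\ep$, so by \eqref{cot} and the Cauchy--Schwarz inequality $g_1$ contributes $O(\ep|I|)$ to \eqref{W}.

Let $x\in I'\in\G$ and $s=s(I')$. The minimal cubes $J$ that meet $3I'$ lie in $3I'$ and have $l(J)\leq2^{s-k}$. Since $g_2$ has mean zero on each of them,
$$|T_sg_2(x)|\lesssim\frac1{|I'|}\sum_{\substack{J\text{ minimal}\\ J\subset3I'}}\big(2^{-s}l(J)\big)^\tau\int_J|g|.$$
For given $J$ and $s$, at most $3^m$ cubes $I'$ occur. Therefore
$$\sum_{I'\in\G}\int_{I'}|T_{s(I')}g_2|\lesssim2^{-k\tau}\int_{3I}|g|\lesssim\ep|I|,$$
which proves \eqref{W}.

\emph{Step 2: stopping time.} We define stopping cubes, starting from $I_*$.
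\begin{itemize}
\item If a stopping cube $I$ is bad, its successors are its admissible children.
\item If it is good, its successors are the maximal admissible $I'\subsetneq I$ such that $I'$ is bad or $\sup_{I'}|\Sigma_{I',I}|>C_2\sqrt\ep$.
\end{itemize}
Call the step from $I$ to a successor $I'$ \emph{large} if both cubes are good. In that case \eqref{osc} gives $W_I\geq\frac12C_2\sqrt\ep$ on $I'$, provided that $C_2$ is large. By \eqref{W}, we can choose $C_2$ so that the successors of $I$ reached by large steps have total measure at most $|I|/8$.

Let $x$ and $a$ be as in the definition of $V$, and consider the chain of stopping cubes containing $I_a(x)$. It cuts the sum defining $V(x)$ into pieces, one for each stopping cube, and each piece is $O(\sqrt\ep)$. A step that is not large begins or ends at a bad cube, so there are at most $2N$ such steps.

Put $q=\lceil N+\lambda\rceil$. If $V(x)>C\sqrt\ep(N+\lambda)$ with $C$ large, the chain must contain at least $q$ large steps. Stop it at the $q$-th one. There are at most $2^{q+2N}$ possible patterns of large and other steps, and the cubes reached by a given pattern have total measure at most $8^{-q}|I_*|$. So the set in question has measure at most $4^{N-q}|I_*|\leq e^{-\lambda}|I_*|$. \qed

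\section{\bf The proof of Theorem \ref{rat}}

Here $m=1$ and $\Q=\RR_d$. Estimate \eqref{Tb} handles the poles that are far from $x$. For the others we use the $TT^*$ method of Stein and Wainger \cite{sw2}. By a limiting argument, we may restrict the supremum in $C_d^{\rm rat}$ to finitely many phases and truncations, and take $s_*$ correspondingly large.

\subsection{Separating the poles}

Fix $x$, $Q$ and an interval of scales. Discard the scales $s$ for which $Q$ has a pole in $2^{s-3}<|z-x|\leq25\cdot2^s$. They contribute $O(d\,Mf(x))$. The remaining scales form at most $d+1$ intervals.

On one such interval, with least element $s_-$, write $Q=Q^{\rm in}+Q^{\rm out}$. Here $Q^{\rm in}$ is the sum of the principal parts at the poles in $|z-x|\leq2^{s_--3}$. Both summands belong to $\RR_d$, and $Q^{\rm out}$ is regular on $I_s(x)$ for every $s$ in the interval. Let
$$\mu(s)=\max_{|z-x|=2^{s-2}}|Q^{\rm in}(z)|.$$
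Since $Q^{\rm in}(\infty)=0$, the Schwarz lemma gives $\mu(s+1)\leq\mu(s)/2$. Also $|Q^{\rm in}|\leq\mu(s)$ on the support of $K_s(x,\cdot)$. So the scales with $\mu(s)\leq1$ contribute at most $Tf(x)+CMf(x)$.

The scales with $\mu(s)>1$ form an interval $[s_-,s_+]$. For such $s$ put $w=\min(s-s_-,s_+-s)$. Each value of $w$ occurs at most twice, and
\begin{equation}\label{sing}
Q\text{ has no pole in }2^{s-w-3}<|z-x|\leq2^s,\qquad\mu(s)\geq2^w.
\end{equation}
Let $U_wf(x)$ be the maximum of $|T_s(e^{iQ}f)(x)|$ over the pairs $(s,Q)$ that arise in this way with a given $w$. Then $U_wf\lesssim Mf$, and
\begin{equation}\label{dec}
C^{\rm rat}_df\lesssim d\,\Big(Mf+Tf+\sum_{w\geq0}U_wf\Big).
\end{equation}

\subsection{Decay in $w$}

Linearize $U_w$ as $Uf(x)=T_{s(x)}(e^{iQ_x}f)(x)$, with $Uf(x)=0$ where no pair arises. Write $s=s(x)$, $s'=s(x')$ and $R=Q_x-Q_{x'}$. The kernel of $UU^*$ is
$$\Gamma(x,x')=\int K_s(x,y)\overline{K_{s'}(x',y)}\,e^{iR(y)}\,dy.$$
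By symmetry we consider only $s'\leq s$. Then $|\Gamma|\lesssim2^{-s}$, and $\Gamma$ vanishes for $|x-x'|>2^{s+1}$. Let $1\leq k\leq w$ and $\eta=2^{-k}$. Let $Z_x$ be the set of real points within $\eta2^s$ of a pole of $Q_x$, so that $|Z_x|\leq2d\eta2^s$.

Suppose that $x'\notin Z_x$. By \eqref{sing}, the circle $|z-x'|=\eta2^{s'-2}$ stays at distance at least $\eta2^{s'-3}$ from the poles of $R$, and $R+Q_{x'}^{\rm in}$ is holomorphic inside it. Cauchy's formula recovers $Q^{\rm in}_{x'}$ outside this circle from the values of $R$, minus any constant, on the circle. Hence
$$2^w\lesssim\eta2^{s'}\max_{|z-x'|=\eta2^{s'-2}}|R'(z)|.$$
If some $J\in\J_k(I_{s'}(x'))$ had $|\av{e^{iR}}{J}|>\eta$, then Lemma \ref{vdc}, with $\nu=2d$ and $\rho=8/\eta$, would give $w\leq C_3kd$ for some $C_3\geq1$.

For $w\geq2C_3d$ we choose $k=\lfloor w/(2C_3d)\rfloor$, which rules this out. Freezing the amplitude on each $J$, we get $|\Gamma(x,x')|\lesssim\eta^\tau2^{-s}$ for $x'\notin Z_x$. Using H\"older's inequality on $Z_x$, we conclude that
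$$\|U^*h\|_2^2\lesssim\int|h|\big(\eta^\tau Mh+(d\eta)^{1/3}M_{3/2}h\big)\lesssim\big(\eta^\tau+(d\eta)^{1/3}\big)\|h\|_2^2.$$
Interpolation with the bounds that follow from $U_wf\lesssim Mf$ gives, for all $w\geq0$ and some $c=c(p,\tau)>0$,
$$\|U_w\|_{p\to p}\lesssim_p\min\big(1,\,d\,2^{-w/(2C_3d)}\big)^{c}.$$
The sum over $w$ is $O_p(d\log(d+1))$. Theorem \ref{rat} now follows from \eqref{dec} and \eqref{Tb}. \qed

\section{\bf Remarks}

1) The dimension of $\Q_{d,m}$ never enters the argument. The number of selected tiles is limited only by almost orthogonality in $L^2$, through Lemma \ref{pack}. The degree appears only through the number $D$ of selections. It does so twice: in the number of transitional scales, and in the logarithm of the bound \eqref{count}. Proposition 2 is designed so that these two costs are added. Estimating each run of good scales separately would multiply them and give $\log^2d$.

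\smallskip
2) For odd kernels the bound is independent of the dimension. Let $K(y)=\Omega(y)|y|^{-m}$ with $\Omega\in L^1(S^{m-1})$ odd. The restriction of $Q\in\Q_{d,m}$ to a line belongs to $\Q_{d,1}$. The method of rotations and the case $m=1$ of \eqref{main} therefore give
$$\|C_{d,m}\|_{p\to p}\leq C\big(p+(p')^2\log(d+1)\big)\|\Omega\|_{L^1(S^{m-1})}$$
with an absolute constant $C$.

\smallskip
3) Rational phases do not obey a logarithmic bound. The function
$$Q(t)=\sum_{1\leq j\leq d/2}\frac{4^jt}{1+16^jt^2}$$
is odd, belongs to $\RR_d$, and satisfies $0\leq Q\leq\frac83$ for $t>0$. So for $d\geq2$,
$$\int_0^1\sin Q(t)\,\frac{dt}t\gtrsim\int_0^1Q(t)\,\frac{dt}t\gtrsim d.$$
Testing on $\chi_{[-2,2]}$ gives $\|C_d^{\rm rat}\|_{p\to p}\gtrsim d$ for the Hilbert kernel. We leave open the gap between $d$ and $d^2\log d$. We also make no claim that the factor $(p')^2$ in \eqref{main} is optimal as $p\to1$.

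\smallskip
4) Theorem \ref{rat} is specific to the line. For $m\geq2$ take $Q(y)=y_1y_2/|y|^2$ and $K(y)=Q(y)|y|^{-m}$. Then $e^{iQ}K$ has nonzero mean on the sphere, so its truncated integrals diverge.

\end{document}
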